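\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
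\newcommand{\bW}{\mathbf{W}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Flat}{Flat}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\MTS}{MTS}
\DeclareMathOperator{\MTM}{MTM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Flat bundles and semi-stable Higgs bundles]{Flat bundles and semi-stable Higgs bundles over quasi-projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category of all flat bundles on a quasi-projective manifold is equivalent to the category of semi-stable pure imaginary filtered Higgs bundles with vanishing Chern numbers. The dimension and the monodromy at infinity are arbitrary, and semi-simplicity is not assumed. The equivalence is canonical and preserves tensor products, pull-backs and cohomology.
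\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $(V,\nabla)$ be a flat complex vector bundle over a K\"ahler manifold $X$. A Hermitian metric $H$ determines a decomposition
\begin{equation}
\nabla=\nabla_H+\psi_H
\end{equation}
into a unitary connection and a self-adjoint $1$-form. The metric is harmonic if $\nabla_H^*\psi_H=0$, and pluriharmonic if $(\nabla_H^{0,1}+\psi_H^{1,0})^2=0$. In the second case $\ol\partial=\nabla_H^{0,1}$ and $\theta=\psi_H^{1,0}$ define a Higgs bundle. For compact $X$, the theorems of Corlette, Donaldson, Hitchin and Simpson \cite{Co1988,Do1987,Hi1987,Si1988} show that this construction identifies semi-simple flat bundles with poly-stable Higgs bundles whose Chern numbers vanish. Simpson later removed the semi-simplicity.

\begin{theorem}[Simpson \cite{Si1992}]\label{simpson}
On a projective manifold, the category of all flat bundles is equivalent to the category of semi-stable Higgs bundles with vanishing Chern numbers.
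\end{theorem}

This is the form of the nonabelian Hodge correspondence that sees the whole pro-algebraic completion of the fundamental group, representations into non-reductive groups, and the singularities of the moduli spaces.

On noncompact manifolds one has to prescribe the behaviour at infinity. Suppose that $X$ is the complement of a simple normal crossing divisor $D$ in a projective manifold $\ol X$. The Higgs field then has logarithmic poles, and the growth of the metric is recorded by a filtered, or parabolic, structure along $D$. A filtered Higgs bundle is called pure imaginary if the eigenvalues of its residues lie in $\sqrt{-1}\,\R$. After the work of Simpson on curves \cite{Si1990}, of Biquard on smooth divisors \cite{Bi1997}, and of Jost--Zuo on harmonic maps of infinite energy \cite{JZ1997}, the semi-simple case was settled in every dimension.

\begin{theorem}[Mochizuki \cite{Mo2006,Mo2007}]\label{mochizuki}
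Tame pure imaginary pluriharmonic metrics identify semi-simple flat bundles on $X$ with poly-stable pure imaginary filtered Higgs bundles on $(\ol X,D)$ with vanishing Chern numbers.
\end{theorem}

Jiang--Li \cite{JL2026} recently constructed pluriharmonic metrics on stable parabolic Higgs sheaves over compact K\"ahler pairs. Another line of work replaces the filtration by a reference metric and uses analytic stability \cite{Si1988,CJY2019,Mo2020}. In that setting Wu--Zhang \cite{WZ2021} constructed Poisson metrics on analytically stable flat bundles. They obtained maps in both directions between stable irreducible flat and Higgs structures on noncompact curves, with the stated aim of a nonabelian Hodge correspondence on noncompact K\"ahler manifolds.

All of these results come from a canonical metric, and such a metric forces poly-stability. They do not give a noncompact version of Theorem \ref{simpson}. Simpson's proof does not extend either, because it rests on formality, which fails for open manifolds \cite{Mor1978}. For instance, the complement of the zero section in a line bundle of degree one over an elliptic curve has the Heisenberg group as its fundamental group, and carries nonzero Massey products. The closest result known to us is due to Tran \cite{Tr2026}, who extended the correspondence to extensions when $X$ is a curve and the residues are nilpotent.

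\subsection{Main results}
We prove the analogue of Theorem \ref{simpson} for every quasi-projective manifold. Let $n=\dim X$ and fix an ample line bundle $L$ on $\ol X$. We write
\begin{itemize}
\item $\Flat(X)$ for the category of all flat complex vector bundles on $X$;
\item $\Higgs(\ol X,D)$ for the category of semi-stable pure imaginary filtered Higgs bundles $(E,\theta)$ on $(\ol X,D)$ with
\begin{equation}\label{chern}
\ch_1(E)\cdot L^{n-1}=0,\qquad \ch_2(E)\cdot L^{n-2}=0.
\end{equation}
\end{itemize}
The definitions are recalled in Section 2. The second condition in \eqref{chern} is omitted when $n=1$.

\begin{theorem}\label{main}
There is a canonical $\C$-linear equivalence
\begin{equation}
F:\Flat(X)\longrightarrow\Higgs(\ol X,D),
\end{equation}
together with natural isomorphisms $V_x\cong F(V)_x$ for $x\in X$, with the following properties.
\begin{enumerate}
\item $F$ is exact and commutes with tensor products and duals.
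\item $F$ commutes with pull-back by every morphism of quasi-projective manifolds.
\item On semi-simple flat bundles, $F$ is the correspondence of Theorem \ref{mochizuki}.
\item For every $V$ and every $q$ there is an isomorphism, functorial in $V$,
\begin{equation}
H^q(X,V)\cong\HH^q\big(\ol X,(\cP_0F(V)\otimes\Omega^\bullet_{\ol X}(\log D),\theta)\big).
\end{equation}
\item The eigenvalues of the monodromy of $V$ around a component $D_i$ of $D$ are the numbers $\exp(2\pi\sqrt{-1}(a-2\alpha))$. Here $a\in(-1,0]$ runs over the weights of $F(V)$ along $D_i$, and $\alpha$ over the eigenvalues of the residue in weight $a$, with multiplicities.
\end{enumerate}
\end{theorem}

In particular $\Higgs(\ol X,D)$ depends neither on $L$ nor, up to canonical equivalence, on the compactification. The case of unipotent monodromy at infinity can be stated without filtrations. For $n=1$ these are the categories considered in \cite{Tr2026}.

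\begin{corollary}\label{cor1}
In every dimension, logarithmic flat bundles on $(\ol X,D)$ with nilpotent residues form a tensor category equivalent to that of semi-stable logarithmic Higgs bundles with nilpotent residues satisfying \eqref{chern}.
\end{corollary}

The next two corollaries extend Simpson's action on the fundamental group \cite{Si1992} and his isosingularity principle \cite{Si1994} to open manifolds.

\begin{corollary}\label{cor2}
The Tannaka group of $\Higgs(\ol X,D)$ at $x\in X$ is the full pro-algebraic completion $\pi_1^{\rm alg}(X,x)$. Scaling the Higgs field defines an action of the discrete group $\R^*$ on $\pi_1^{\rm alg}(X,x)$, which commutes with all homomorphisms induced by pointed morphisms of quasi-projective manifolds.
\end{corollary}

\begin{corollary}\label{cor3}
Let $V$ be a flat bundle with monodromy $\rho:\pi_1(X,x)\to GL_r(\C)$. Then $V$ and $F(V)$ have equivalent deformation groupoids over every Artin local $\C$-algebra. The completed local ring of the scheme $\Hom(\pi_1(X,x),GL_r)$ at $\rho$ pro-represents the deformations of $F(V)$ framed at $x$.
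\end{corollary}

We outline the proof. A pluriharmonic metric places a flat bundle and a Higgs bundle in one family of $\lambda$-connections, at $\lambda=1$ and $\lambda=0$. We consider successive extensions of such families in Mochizuki's category of mixed twistor $\cD$-modules \cite{Mo2015}. We first show that each of them specializes at $\lambda=0$ to a filtered Higgs bundle. We do not try to realize an arbitrary flat bundle as a member of such a family. Instead we show that it \emph{embeds} in one, and likewise on the Higgs side. The sub-objects at $\lambda=1$ and at $\lambda=0$ are then matched by a canonical trivialization of mixed twistor structures over the affine line. This trivialization takes the place of formality. Finally we use the resulting equivalence, with the Lefschetz theorem, to identify the Higgs bundles obtained with the semi-stable ones.

Several ingredients have precedents. Mixed twistor structures, and the idea that they should exist on completions of fundamental groups, are due to Simpson \cite{Si1997}. Pridham \cite{Pr2016} constructed and split such structures on homotopy types, with restrictions on the monodromy at infinity in the open case. Bakker--Brunebarbe--Tsimerman \cite{BBT2024} used mixed twistor $\cD$-modules to study deformation rings of local systems on quasi-projective varieties; see also \cite{Ba2026}. The embedding argument is modelled on the use of universal extensions for variations of mixed Hodge structure \cite{HZ1987,Ha1998,DE2022}. Lemma \ref{split} is the twistor form of Deligne's splitting \cite{De1971}. Proposition \ref{semistable} follows the plan of \cite[Theorem 2]{Si1992}, whose logarithmic version without weights is due to Langer \cite{La2022}.

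The deep inputs are results of Mochizuki, stated in Theorems \ref{KH} and \ref{MTM}. They are the reason why $\ol X$ is assumed projective. We do not treat irregular singularities, or the more general K\"ahler manifolds of \cite{WZ2021}.

\subsection{Organization}
Section 2 fixes the notation, states the results we quote, and contains two local calculations. Theorem \ref{main} is proved in Section 3, and its corollaries in Section 4.

\section{Preliminaries}
\subsection{Base spaces and filtered bundles}
Throughout, $\ol X$ is a connected projective manifold and $D=D_1\cup\dots\cup D_k$ is a simple normal crossing divisor. We work in the analytic topology. A morphism of pairs $g:(\ol Y,D_Y)\to(\ol X,D)$ is a morphism that maps $Y=\ol Y\setminus D_Y$ into $X$. Every morphism of quasi-projective manifolds has this form for suitable compactifications.

\begin{defn}
A \emph{filtered bundle} is a locally free $\cO_{\ol X}(*D)$-module $E$ of finite rank, with $\cO_{\ol X}$-submodules $\cP_aE$ for $a\in\R^k$, which locally has a frame $v_1,\dots,v_r$ and weights $b^1,\dots,b^r\in\R^k$ such that
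\begin{equation}
\cP_aE=\bigoplus_{j=1}^r\cO_{\ol X}\Big(\sum_i\lfloor a_i-b^j_i\rfloor D_i\Big)v_j\qquad\text{for all }a.
\end{equation}
Such a frame is called \emph{adapted}.
\end{defn}

Morphisms are required to preserve every $\cP_a$. A short sequence is exact if it is exact on every $\cP_a$. It is then locally split, because an adapted frame of the quotient can be lifted. Tensor products, duals and pull-backs are defined through adapted frames: the weights are added, negated, or pulled back as the real divisors $\sum_ib^j_iD_i$. The sheaf of local morphisms from $E$ to $E'$ is $\cP_0(E^\vee\otimes E')$. We write $\Gr^i_bE$ for the bundle on $D_i$ obtained by taking the graded piece of weight $b$ in the $i$-th index, the other indices being zero.

\subsection{Stability of filtered Higgs bundles}
A \emph{filtered Higgs bundle} is a filtered bundle $E$ with a Higgs field $\theta$ such that $\theta(\cP_aE)\subset\cP_aE\otimes\Omega^1_{\ol X}(\log D)$ for all $a$. Its Chern character is
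\begin{equation}\label{chformula}
\ch(E)=\Big(\int_{[0,1]^k}e^{-\sum a_iD_i}\,da\Big)^{-1}\int_{[0,1]^k}e^{-\sum a_iD_i}\ch(\cP_aE)\,da.
\end{equation}
This is the formula of Iyer--Simpson \cite{IS2008}. In degrees one and two it gives the classes used in \cite{Mo2006}; see \cite{Ta}. We apply it also to a saturated submodule $G\subset E$, with $\cP_aG=G\cap\cP_aE$. The slope is $\ch_1\cdot L^{n-1}/\rank$. We call $E$ \emph{semi-stable} (resp.\ \emph{stable}) if every nonzero proper saturated $\theta$-invariant submodule has slope at most (resp.\ less than) that of $E$.

\begin{theorem}[Mochizuki \cite{Mo2006,Mo2007}]\label{KH}
\leavevmode
\begin{enumerate}
\item An irreducible flat bundle on $X$ has a tame pure imaginary pluriharmonic metric, unique up to a constant. The associated Higgs bundle, filtered by the order of growth of its sections, is a stable object of $\Higgs(\ol X,D)$. This gives a bijection between the isomorphism classes of irreducible flat bundles and of stable objects. The local monodromy is given by the rule in Theorem \ref{main}(5).
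\item If $n=2$, a stable filtered Higgs bundle satisfies $2\rank(E)\ch_2(E)\le\ch_1(E)^2$.
\item If $n\geq3$ and $E$ is semi-stable, there are arbitrarily large $m$ such that the restriction of $E$ to a general member of $|mL|$ is semi-stable.
\end{enumerate}
\end{theorem}

Let $\cC_1=\Flat(X)$. Let $\cC_0$ be the full subcategory of $\Higgs(\ol X,D)$ consisting of the successive extensions of stable objects of $\Higgs(\ol X,D)$. Any such successive extension is semi-stable, pure imaginary and satisfies \eqref{chern}. We show in Proposition \ref{semistable} that $\cC_0$ is all of $\Higgs(\ol X,D)$.

\begin{lemma}\label{abelian}
The category $\cC_0$ is abelian, and its kernels and cokernels are computed on each $\cP_a$. For $x\in X$, the functor $E\mapsto E_x$ is exact and faithful.
\end{lemma}
\begin{proof}
A nonzero morphism between stable objects of slope zero is an isomorphism. Let $S$ be stable, let $B$ have a filtration $B_\bullet$ with stable quotients, and let $u:S\to B$ be nonzero. If $j$ is the least index with $u(S)\subset B_j$, then $S\to B_j/B_{j-1}$ is an isomorphism. Hence $B_j=B_{j-1}\oplus S$ and $B/S\in\cC_0$.

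Now let $u:A\to B$ be any morphism, and let $S\subset A$ be the first step of a filtration with stable quotients. If $u(S)=0$, the induced map $\ol u:A/S\to B$ has the same image and cokernel as $u$, and $\ker u$ is an extension of $\ker\ol u$ by $S$. If $u(S)\ne0$, the induced map $\ol u:A/S\to B/S$ has the same kernel and cokernel as $u$, and the image of $u$ is an extension of that of $\ol u$ by $S$. By induction on $\rank A$, the kernel, image and cokernel of $u$, formed on each $\cP_a$, belong to $\cC_0$. Both assertions follow.
\end{proof}

To treat the two categories together, we put
\begin{equation}
\HH^q(A)=\begin{cases}\HH^q\big(\ol X,(\cP_0A\otimes\Omega^\bullet_{\ol X}(\log D),\theta)\big),&A\in\cC_0,\\ H^q(X,A),&A\in\cC_1.\end{cases}
\end{equation}
In both cases $\Hom(A,B)=\HH^0(A^\vee\otimes B)$. An extension of $A$ by $B$ has a class in $\HH^1(A^\vee\otimes B)$, which is functorial in $B$ and vanishes exactly when the extension splits.

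\subsection{Mixed twistor structures and modules}
A \emph{mixed twistor structure} \cite{Si1997} is a vector bundle $Z$ on $\mathbb P^1$ with a finite increasing filtration $W$ by sub-bundles, such that $\Gr^W_wZ$ is a direct sum of copies of $\cO(w)$. These form a rigid abelian tensor category $\MTS$, whose kernels and cokernels are those of the underlying bundles. We write $Z_\lambda$ for the fibre at $\lambda\in\C$.

\begin{lemma}\label{split}
There is an exact faithful tensor functor $\Gamma$ from $\MTS$ to vector spaces, with canonical isomorphisms of tensor functors $\Gamma(Z)\cong Z_\lambda$ for all $\lambda\in\C$. In particular there is a canonical isomorphism of tensor functors $\tau:Z_1\to Z_0$.
\end{lemma}
\begin{proof}
Inside $Z(*\infty)$, put $Z^\sharp=\sum_w(W_wZ)(-w\cdot\infty)$. If $\mu$ is a coordinate at $\infty$ and $Z=\bigoplus Z^w$ is a local splitting of $W$, then $Z^\sharp=\bigoplus\mu^wZ^w$ near $\infty$. So $Z\mapsto Z^\sharp$ is a tensor functor, and $Z^\sharp$ is a successive extension of the trivial bundles $(\Gr^W_wZ)(-w\cdot\infty)$. Since $H^1(\mathbb P^1,\cO)=0$, the bundle $Z^\sharp$ is trivial. It agrees with $Z$ over $\C$. Take $\Gamma(Z)=H^0(\mathbb P^1,Z^\sharp)$, with the evaluation maps.
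\end{proof}

Put $\cX=\ol X\times\C$ and $\cD=D\times\C$, and let $\lambda$ be the coordinate on $\C$. Differential forms on $\cX$ are always relative to $\C$. Let $\sR$ be the sheaf of rings generated by $\cO_\cX$ and the operators $\lambda\xi$, where $\xi$ is a vector field on $\ol X$. Let $\sR_{\log}$ be the subring obtained by allowing only vector fields tangent to $D$. An $\sR$-module $\sM$ is the same as an $\cO_\cX$-module with a flat $\lambda$-connection $\nabla$. Its de Rham complex is $\DR(\sM)=(\sM\otimes\Omega^\bullet,\nabla)$. For $u=(a,\alpha)\in\R\times\sqrt{-1}\,\R$, set
\begin{equation}\label{pe}
\mathfrak p(\lambda,u)=a+2\operatorname{Re}(\lambda\ol\alpha),\qquad
\mathfrak e(\lambda,u)=\alpha-a\lambda-\ol\alpha\lambda^2.
\end{equation}

\begin{defn}
Let $\sV$ be a locally free $\cO_\cX(*\cD)$-module with a flat $\lambda$-connection. A \emph{KMS structure at $\lambda_0$} is a structure of filtered bundle on the germ of $\sV$ along $\ol X\times\{\lambda_0\}$ with two properties. First, $\nabla$ is logarithmic on each $\cP_a\sV$. Second, the residue on $\Gr^i_b\sV$ is annihilated by a product of factors $\Res-\mathfrak e(\lambda,u)$ with $\mathfrak p(\lambda_0,u)=b$.
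\end{defn}

This is the regular, pure imaginary case of the notion in \cite[\S5.1]{Mo2015}. Since $\mathfrak p$ and $\mathfrak e$ are additive in $u$, tensor products, duals and pull-backs of KMS structures are KMS structures.

An \emph{algebraic mixed twistor $\cD$-module} on $X$ is a mixed twistor $\cD$-module $\bV$ on $\ol X$ with $\bV=\bV[*D]$. It consists of two $\sR$-modules, a sesquilinear pairing and a weight filtration. We denote by $\sM(\bV)$ the module that depends covariantly on $\bV$, and put $\sV(\bV)=\sM(\bV)(*\cD)$. The theory builds on the pure case \cite{Sa2005,Mo2007}, and we use it only through the following statement. Shifts and Tate twists are normalized so that the trivial harmonic bundle gives the unit object $\one$, and so that $H^q$ corresponds to the $q$-th cohomology of a local system.

\begin{theorem}[Mochizuki \cite{Mo2007,Mo2015}]\label{MTM}
\leavevmode
\begin{enumerate}
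\item[(T1)] Algebraic mixed twistor $\cD$-modules on $X$ form a $\C$-linear abelian category $\MTM(X)$, on which $\sM$ and $\sV$ are exact. For a point the category is $\MTS$, and $\sM$ is restriction to $\C$.
\item[(T2)] A tame pure imaginary harmonic bundle defines an object $\bT$ of $\MTM(X)$, which is simple if the flat bundle is irreducible. The module $\sV(\bT)$ has a KMS structure at every $\lambda_0$. At $\lambda=1$ it restricts on $X$ to the given flat bundle. The KMS structure at $0$ restricts at $\lambda=0$ to the associated filtered Higgs bundle.
\item[(T3)] Let $\cS(X)\subset\MTM(X)$ consist of the successive extensions of the objects $\bT\otimes\cO(w)$, with $\bT$ as in {\rm(T2)} and $w\in\mathbb Z$. It is a rigid abelian tensor category, and morphisms of pairs induce exact tensor functors of pull-back. The functor $\sV$ commutes with tensor products, duals and pull-backs.
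\item[(T4)] Let $p$ be the map from $X$ to a point. The functor $p^*:D^b(\MTS)\to D^b(\MTM(X))$ has a right adjoint $p_*$. For $\bV\in\cS(X)$, the mixed twistor structure $H^q(\bV):=H^q(p_*\bV)$ satisfies
\begin{equation}
H^q(\bV)|_{\C}\cong R^q{\rm pr}_{\C*}\DR(\sM(\bV)).
\end{equation}
This isomorphism is functorial in $\bV$ and compatible with the identification $H^q(p^*Z\otimes\bV)=Z\otimes H^q(\bV)$ for $Z\in\MTS$.
\item[(T5)] If $\sV=\sV(\bV)$ has a KMS structure at every point of $\C$, then near $\ol X\times\{\lambda_0\}$
\begin{equation}
\sM(\bV)=\sR\otimes_{\sR_{\log}}(\cP_0\sV)(\cD),
\end{equation}
where $\cP$ is the KMS structure at $\lambda_0$.
\end{enumerate}
\end{theorem}

Statement (T2) is proved in \cite{Mo2007}. The others are collected from \cite{Mo2015}: see Chapter 7 for the category and projective direct images, Sections 9.1, 11.3 and 11.4 for tensor products, Chapter 14 for the algebraic category and its six operations, and Sections 5.3 and 11.2 for the localization $[*D]$. Pull-back to a point $x\in X$ gives an exact tensor functor $\cS(X)\to\MTS$, which we denote by $\bV\mapsto\bV_x$.

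\subsection{Two local calculations}
Both lemmas are standard in the theory. We include their proofs because the argument of Section 3 depends on their precise form.

\begin{lemma}\label{unique}
Suppose that $\sV$ and $\sV'$ have KMS structures at $\lambda_0$. Every local horizontal homomorphism $\varphi:\sV\to\sV'$ preserves them. In particular a KMS structure at $\lambda_0$ is unique, also locally on $\ol X$.
\end{lemma}
\begin{proof}
By Hartogs' theorem it suffices to work at a general point of $D_i$, and we may assume $\varphi\ne0$. Let $c$ be the least number such that $\varphi(\cP_b\sV)\subset\cP_{b+c}\sV'$ for all $b\in\R$. For some $b$, the induced map $\Gr^i_b\sV\to\Gr^i_{b+c}\sV'$ is nonzero. It commutes with the residues, so $\mathfrak e(\lambda,u)=\mathfrak e(\lambda,u')$ identically in $\lambda$ for some $u,u'$ with $\mathfrak p(\lambda_0,u)=b$ and $\mathfrak p(\lambda_0,u')=b+c$. By \eqref{pe}, the polynomial $\mathfrak e(\cdot,u)$ determines $u$. Hence $c=0$.
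\end{proof}

\begin{lemma}\label{log}
Let $\sL$ be a locally free $\cO_\cX$-module with a flat logarithmic $\lambda$-connection, and let $\sM=\sR\otimes_{\sR_{\log}}\sL(\cD)$. The natural map
\begin{equation}\label{logmap}
\sL\otimes\Omega^\bullet(\log D)\longrightarrow\DR(\sM),
\end{equation}
induced by the inclusions $\Omega^q(\log D)\subset\Omega^q(D)$, is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Take coordinates with $D=\{z_1\cdots z_l=0\}$. The map is a morphism of complexes because $\lambda\partial_i\circ z_i\in\sR_{\log}$. Filter $\sR$ by the order of operators, so that $\Gr\sR=\cO_\cX[\xi_1,\dots,\xi_n]$, where $\xi_i$ is the symbol of $\lambda\partial_i$. The module $\sM$ is the zeroth homology of the logarithmic Spencer complex with terms $\sR\otimes\Lambda^q\Theta(-\log D)\otimes\sL(\cD)$. The associated graded of this complex is the Koszul complex of the regular sequence $z_1\xi_1,\dots,z_l\xi_l,\xi_{l+1},\dots,\xi_n$. Therefore, for the induced filtration $F$ of $\sM$,
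\begin{equation}
\Gr^F\sM=\sL(\cD)[\xi]/(z_1\xi_1,\dots,z_l\xi_l,\xi_{l+1},\dots,\xi_n).
\end{equation}
Let the $m$-th step of $\DR(\sM)$ be $F_{m+\bullet}\sM\otimes\Omega^\bullet$, and let that of the logarithmic complex be its part in degrees $\geq-m$. The graded differential is zero on the logarithmic complex, and is $\sum\xi_i\,dz_i\wedge$ on $\DR(\sM)$.

By the K\"unneth formula and flat base change from $\C[z_1,\dots,z_n]$, the graded map can be checked in one variable. For $i>l$ there is nothing to prove. For $i\le l$, multiplication by $\xi_i$ on $z_i^{-1}\C[z_i,\xi_i]/(z_i\xi_i)$ has kernel $\C[z_i]$ and cokernel $z_i^{-1}\C[z_i]$. These are the coefficients of the logarithmic forms of degrees zero and one. So \eqref{logmap} is a graded quasi-isomorphism. The filtrations are exhaustive and bounded below, which proves the lemma.
\end{proof}

\section{Twistor extensions and existence of the correspondence}
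We write $\cS=\cS(X)$. The first task is to specialize an object of $\cS$ at $\lambda=0$. For this we need a filtered structure along all of $D$, including the crossings.

\begin{proposition}\label{kms}
For $\bV\in\cS$, the module $\sV(\bV)$ has a KMS structure at every $\lambda_0$. A short exact sequence in $\cS$ gives a short exact sequence of filtered bundles.
\end{proposition}
\begin{proof}
Let $0\to\bV'\to\bV\to\bV''\to0$ be exact in $\cS$, and denote the corresponding meromorphic modules by $\sV',\sV,\sV''$. Assume that $\sV'$ and $\sV''$ have KMS structures at every point of $\C$. We construct a KMS structure on $\sV$ at $\lambda_0$ for which the sequence is exact. The proposition then follows from (T2) and Lemma \ref{unique}, by induction on the length.

Tensor the sequence with $(\bV'')^\vee$ and pull it back along $\one\to(\bV'')^\vee\otimes\bV''$. This gives an exact sequence
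\begin{equation}
0\to\bN'\to\bN\to\one\to0,\qquad\bN'=(\bV'')^\vee\otimes\bV'.
\end{equation}
Here $\sV(\bN)$ is the sheaf of homomorphisms $\sV''\to\sV$ whose composite with $\sV\to\sV''$ is scalar. The module $\sV(\bN')=(\sV'')^\vee\otimes\sV'$ has a KMS structure at every point, so (T5) and Lemma \ref{log} apply to $\bN'$.

By (T5), the horizontal section $1$ belongs to $\sM(\one)$. Near a point of $\ol X\times\{\lambda_0\}$, lift it to a section $s$ of $\sM(\bN)$. Then $\nabla s$ is a closed section of $\sM(\bN')\otimes\Omega^1$. By Lemma \ref{log}, we can change $s$ by a section of $\sM(\bN')$ so that
\begin{equation}\label{logsplit}
\nabla s\in\cP_0\big((\sV'')^\vee\otimes\sV'\big)\otimes\Omega^1(\log D).
\end{equation}
The image of $s$ in $\sV(\bN)$ is a local splitting $\sV''\to\sV$ of $\cO_\cX(*\cD)$-modules. Define
\begin{equation}
\cP_a\sV=\cP_a\sV'\oplus s(\cP_a\sV'').
\end{equation}
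By \eqref{logsplit}, $\nabla$ is logarithmic on each $\cP_a\sV$. Its residues on the graded pieces are block triangular, with the residues of $\sV'$ and $\sV''$ on the diagonal. So this is a local KMS structure. The local structures glue by Lemma \ref{unique}.
\end{proof}

Let $\Phi_0\bV$ be the restriction to $\lambda=0$ of the KMS structure at $0$. It is a filtered Higgs bundle. Let $\Phi_1\bV$ be the restriction of $\sV(\bV)$ to $X\times\{1\}$. It is a flat bundle. For $\lambda\in\{0,1\}$ we have $(\Phi_\lambda\bV)_x=(\bV_x)_\lambda$, so Lemma \ref{split} gives isomorphisms
\begin{equation}\label{taux}
\tau_x:(\Phi_1\bV)_x\longrightarrow(\Phi_0\bV)_x,\qquad x\in X.
\end{equation}
They are functorial in $\bV$ and compatible with tensor products and pull-backs.

\begin{proposition}\label{realization}
Let $\lambda\in\{0,1\}$. Then $\Phi_\lambda$ is an exact functor $\cS\to\cC_\lambda$ which commutes with tensor products, duals and pull-backs. Every simple object of $\cC_\lambda$ is in its essential image. There are isomorphisms, functorial in $\bV$,
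\begin{equation}\label{fibre}
H^q(\bV)_\lambda\cong\HH^q(\Phi_\lambda\bV).
\end{equation}
\end{proposition}
\begin{proof}
Functoriality follows from Lemma \ref{unique}, and exactness from Proposition \ref{kms}. By (T2) and Theorem \ref{KH}(1), $\Phi_0$ takes values in $\cC_0$, and all simple objects of $\cC_0$ and $\cC_1$ occur. Compatibility with the three operations follows from (T3) and the uniqueness of KMS structures.

By (T4), (T5) and Lemma \ref{log}, near the given $\lambda$ the bundles $H^q(\bV)$ are the cohomology sheaves of
\begin{equation}
R\,{\rm pr}_{\C*}\big(\cP_0\sV(\bV)\otimes\Omega^\bullet(\log D)\big).
\end{equation}
This is a perfect complex whose formation commutes with derived base change. Its cohomology sheaves are locally free. Hence $H^q(\bV)_\lambda$ is the hypercohomology of the logarithmic complex restricted to $\ol X\times\{\lambda\}$.

For $\lambda=0$ this is \eqref{fibre}. For $u\in\R\times\sqrt{-1}\,\R$ we have $\mathfrak p(1,u)=a$ and $\mathfrak e(1,u)=2\alpha-a$. So at $\lambda=1$ the eigenvalues of the residues on $\cP_0\sV(\bV)$ have real part in $[0,1)$. By Deligne's comparison theorem \cite{De1970}, the logarithmic complex then computes $H^q(X,\Phi_1\bV)$.
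\end{proof}

Tensor products, duals and pull-backs of filtered bundles are exact. Since the stable objects come from $\cS$, Proposition \ref{realization} shows that these operations preserve $\cC_0$.

A morphism between $\Phi_\lambda\bV$ and $\Phi_\lambda\bV'$ need not come from $\cS$. Nevertheless such morphisms can be transported between the two values of $\lambda$.

\begin{proposition}\label{hom}
For $\bV,\bV'\in\cS$ there is a bijection
\begin{equation}
\Hom(\Phi_1\bV,\Phi_1\bV')\longrightarrow\Hom(\Phi_0\bV,\Phi_0\bV'),\qquad f\mapsto f^0,
\end{equation}
such that $f^0_x=\tau_xf_x\tau_x^{-1}$ for every $x\in X$.
\end{proposition}
\begin{proof}
Put $\bN=\bV^\vee\otimes\bV'$ and $Z=H^0(\bN)$. The complex $p_*\bN$ has no cohomology in negative degrees, so there is a canonical map $Z\to p_*\bN$. Let
\begin{equation}\label{counit}
e:p^*Z\longrightarrow\bN
\end{equation}
be its adjoint. By adjunction, $H^0(e)$ is surjective. We have $\Phi_\lambda(p^*Z)=Z_\lambda\otimes\one$. So \eqref{fibre} shows that $\Phi_\lambda(e)$ induces a surjection
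\begin{equation}
Z_\lambda\longrightarrow\HH^0(\Phi_\lambda\bN)=\Hom(\Phi_\lambda\bV,\Phi_\lambda\bV').
\end{equation}
The two spaces have the same dimension, so this map is bijective. Define $f\mapsto f^0$ by $\tau:Z_1\to Z_0$. For each $x$, the map $e_x:Z\to\bV_x^\vee\otimes\bV'_x$ is a morphism in $\MTS$. It therefore commutes with $\tau$, which gives the formula.
\end{proof}

\begin{proposition}\label{embed}
Let $\lambda\in\{0,1\}$. Every object of $\cC_\lambda$ is a sub-object of $\Phi_\lambda\bV$ for some $\bV\in\cS$.
\end{proposition}
\begin{proof}
\emph{Step 1. Every $\bN\in\cS$ admits a monomorphism $\bN\to\bW$ in $\cS$ that induces zero on $H^1$.} Represent $p_*\bN$ by a bounded complex in $\MTS$, and let $Z$ be its object of $1$-cocycles. The map $Z[-1]\to p_*\bN$ is surjective on $H^1$. Its adjoint $p^*Z[-1]\to\bN$ is the class of an extension
\begin{equation}
0\to\bN\to\bW\to p^*Z\to0
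\end{equation}
in $\MTM(X)$. Since $\cS$ is closed under extensions, $\bW\in\cS$. The composite $p^*Z[-1]\to\bN\to\bW$ is zero, hence so is its adjoint $Z[-1]\to p_*\bN\to p_*\bW$. Thus $H^1(\bN)\to H^1(\bW)$ is zero.

\emph{Step 2. For $\bQ,\bV\in\cS$ there is a monomorphism $\bV\to\bU$ in $\cS$ such that $H^1(\bQ^\vee\otimes\bV)\to H^1(\bQ^\vee\otimes\bU)$ is zero.} Choose $\bQ^\vee\otimes\bV\to\bW$ as in Step 1. Let $\bU$ be the push-out of
\begin{equation}
\bQ\otimes\bW\longleftarrow\bQ\otimes\bQ^\vee\otimes\bV\longrightarrow\bV,
\end{equation}
where the second arrow is evaluation. The map $\bV\to\bU$ is a push-out of a monomorphism, so it is a monomorphism. The map $\bQ\otimes\bW\to\bU$ has an adjoint $\bW\to\bQ^\vee\otimes\bU$, and $\bQ^\vee\otimes\bV\to\bQ^\vee\otimes\bU$ factors through it. This proves Step 2.

\emph{Step 3.} We argue by induction on the length of $A\in\cC_\lambda$. Choose an exact sequence $0\to A'\to A\to Q\to0$ with $Q$ simple. By Proposition \ref{realization}, $Q=\Phi_\lambda\bQ$ for some $\bQ$. By induction, $A'\subset\Phi_\lambda\bV$ for some $\bV$. Take $\bU$ as in Step 2. By \eqref{fibre}, the class of the extension maps to zero in $\HH^1(Q^\vee\otimes\Phi_\lambda\bU)$. Hence the injection $A'\to\Phi_\lambda\bU$ extends to $A$. Together with $A\to Q$, it embeds $A$ in $\Phi_\lambda(\bU\oplus\bQ)$.
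\end{proof}

\begin{proposition}\label{equivalence}
There is a canonical equivalence $F:\cC_1\to\cC_0$, with natural isomorphisms $\tau_x:V_x\to F(V)_x$, such that $F\Phi_1\cong\Phi_0$ compatibly with \eqref{taux}. It has properties {\rm(1), (2), (3)} and {\rm(5)} of Theorem \ref{main}.
\end{proposition}
\begin{proof}
Let $\bV\in\cS$. We claim that the sub-objects of $\Phi_1\bV$ and of $\Phi_0\bV$ correspond bijectively, $V\mapsto V^0$, by the rule
\begin{equation}\label{rule}
V^0_x=\tau_x(V_x)\qquad\text{for all }x\in X.
\end{equation}
Given $V\subset\Phi_1\bV$, embed the quotient in some $\Phi_1\bV'$ by Proposition \ref{embed}. Then $V=\ker f$ for a morphism $f:\Phi_1\bV\to\Phi_1\bV'$. By Proposition \ref{hom} and Lemma \ref{abelian}, $V^0=\ker f^0$ satisfies \eqref{rule}. A sub-object is determined by its fibre at one point, so $V^0$ is unique. The same argument works with $0$ and $1$ exchanged. This proves the claim.

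For each $V\in\cC_1$ choose an embedding $V\subset\Phi_1\bV$, and put $F(V)=V^0$. Let $u:V\to V'$ be a morphism, with $V'\subset\Phi_1\bV'$. Its graph is a sub-object of $\Phi_1(\bV\oplus\bV')$. The corresponding sub-object of $\Phi_0(\bV\oplus\bV')$ is contained in $F(V)\oplus F(V')$. It projects isomorphically onto $F(V)$, since it does so on fibres. It is therefore the graph of a morphism $F(u)$, and
\begin{equation}\label{Fu}
F(u)_x=\tau_xu_x\tau_x^{-1}\qquad\text{for all }x\in X.
\end{equation}
By \eqref{Fu}, $F$ is a $\C$-linear exact faithful functor. Taking $u$ to be the identity shows that $(F(V),\tau_x)$ is independent of the embedding, up to a unique isomorphism. Exchanging $0$ and $1$ gives a quasi-inverse.

The sub-objects $V\otimes V'$ and $F(V)\otimes F(V')$ of $\Phi_1(\bV\otimes\bV')$ and $\Phi_0(\bV\otimes\bV')$ satisfy \eqref{rule}. By independence of the embedding, we get an isomorphism $F(V\otimes V')\cong F(V)\otimes F(V')$ compatible with the maps $\tau_x$. Its naturality and the coherence conditions can be checked on a fibre, where they are clear. So $F$ is a tensor functor, and it commutes with duals. In the same way, for a morphism of pairs $g$, the sub-objects $g^*V\subset\Phi_1(g^*\bV)$ and $g^*F(V)\subset\Phi_0(g^*\bV)$ satisfy \eqref{rule}. This proves (1) and (2).

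If $V$ is semi-simple, take for $\bV$ the object given by (T2). This proves (3). The two collections of numbers in (5) are additive in exact sequences, so (5) follows from (3) and Theorem \ref{KH}(1).
\end{proof}

We now identify the target of $F$. In dimension at least three, the proof uses the equivalence just constructed.

\begin{proposition}\label{semistable}
Every object of $\Higgs(\ol X,D)$ is a successive extension of stable objects satisfying \eqref{chern}. That is, $\cC_0=\Higgs(\ol X,D)$.
\end{proposition}
\begin{proof}
For $n=1$, a Jordan--H\"older filtration has the required form.

Let $n=2$. We prove by induction on the rank that a semi-stable pure imaginary $E$ of slope zero has $\ch_2(E)\le0$, with equality only if $E\in\cC_0$. If $E$ is stable, this follows from Theorem \ref{KH}(2) and the Hodge index theorem. Otherwise there is a nonzero proper saturated $\theta$-invariant submodule $G$ of slope zero. Put
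\begin{equation}
\cP_aG=G\cap\cP_aE,\qquad\cP_aQ=(\cP_aE/\cP_aG)^{\vee\vee}.
\end{equation}

We check that these are filtered bundles. All the sheaves are reflexive on a surface, hence locally free. If one of them contains another with quotient annihilated by the equation of $D_i$, that quotient has projective dimension at most one, so it is locally free on $D_i$. Thus $\cP_0G|_{D_i}$ and $\cP_0Q|_{D_i}$ carry flags of sub-bundles, and by reflexivity these flags determine all the $\cP_a$. At a crossing, the two flags in the fibre have a common splitting. This splitting lifts to an adapted frame.

Both $G$ and $Q$ are semi-stable, pure imaginary and of slope zero. The cokernel $T_a$ of $\cP_aE\to\cP_aQ$ has finite length, and \eqref{chformula} gives
\begin{equation}
\ch_2(E)=\ch_2(G)+\ch_2(Q)-\int_{[0,1]^k}\operatorname{length}(T_a)\,da.
\end{equation}
By induction $\ch_2(E)\le0$. If equality holds, then $G,Q\in\cC_0$ and the integral vanishes. The length of $T_a$ is periodic in $a$ and constant on half-open boxes, so $T_a=0$ for all $a$. Hence $E$ is an extension of $Q$ by $G$.

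Let $n\ge3$, and assume the proposition in dimension $n-1$. Let $E\in\Higgs(\ol X,D)$. Call a hypersurface $Y$ \emph{suitable} if it is a general member of a very ample system $|mL|$ as in Theorem \ref{KH}(3). For such $Y$, the induction hypothesis and Proposition \ref{equivalence} show that $E|_Y$ corresponds to a flat bundle on $Y\setminus D$. By the Lefschetz theorem for quasi-projective manifolds \cite[Part II, \S5.1]{GM1988}, the map $\pi_1(Y\setminus D)\to\pi_1(X)$ is an isomorphism. So there is a flat bundle $V_Y$ on $X$ with
\begin{equation}
F(V_Y)|_Y\cong E|_Y.
\end{equation}

Fix one suitable $Y$ and put $E'=F(V_Y)$. Let $Y'$ be suitable and general with respect to $Y$. The restrictions of $V_Y$ and $V_{Y'}$ to $(Y\cap Y')\setminus D$ both correspond to $E|_{Y\cap Y'}$, so they are isomorphic. The fundamental group of $(Y\cap Y')\setminus D$ maps onto $\pi_1(X)$, again by the Lefschetz theorem. Hence $V_Y\cong V_{Y'}$. We conclude that
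\begin{equation}\label{restriso}
E|_{Y'}\cong E'|_{Y'}
\end{equation}
for hypersurfaces $Y'$ of arbitrarily large degree, with the same $E'$.

Put $\mathcal H=\cP_0(E^\vee\otimes E')$. By the lemma of Enriques--Severi, we may take the degree of $Y'$ so large that
\begin{equation}
H^1(\mathcal H(-Y'))=0,\quad H^0(\mathcal H(-Y')|_{Y'})=0,\quad H^0(\mathcal H\otimes\Omega^1_{\ol X}(\log D)(-Y'))=0.
\end{equation}
By the first condition, \eqref{restriso} lifts to a morphism of filtered bundles $\varphi:E\to E'$. The section $\theta'\varphi-\varphi\theta$ of $\mathcal H\otimes\Omega^1_{\ol X}(\log D)$ has zero image in $\mathcal H|_{Y'}\otimes\Omega^1_{Y'}(\log D)$. By the conormal sequence and the second condition, it vanishes along $Y'$. By the third it vanishes identically. Finally, the determinant of $\varphi:\cP_aE\to\cP_aE'$ has no zero on the ample divisor $Y'$, so it has no zero at all. Thus $E\cong E'\in\cC_0$.
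\end{proof}

It remains to compare cohomology. For $V=\Phi_1\bV$ the comparison is given by \eqref{fibre} and $\tau$. A general $V$ is only a sub-object of $\Phi_1\bV$. We move it in a family whose total space belongs to the ind-category of $\cS$.

\begin{proposition}\label{cohomology}
There are isomorphisms $\HH^q(V)\cong\HH^q(F(V))$, functorial in $V\in\cC_1$.
\end{proposition}
\begin{proof}
Let $T$ be the Tannaka group of $(\MTS,\Gamma)$, so that $\MTS$ is the category of finite-dimensional representations of $T$ \cite{DM1982}. We identify $Z_0$ and $Z_1$ with $\Gamma(Z)$ for all $Z$. The ring $A=\cO(T)$, with the action by translation, is an algebra in the ind-category of $\MTS$. An $A$-module in this ind-category is a $T$-equivariant quasi-coherent sheaf on $T$. It is therefore free over $A$. We regard $\C$ as an $A$-module by evaluation at the identity. All exact functors, and the functors $H^q$ and $\HH^q$, are extended to ind-objects by passing to the limit.

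Write $V=\ker f$ with $f:\Phi_1\bV\to\Phi_1\bV'$, and put $V^1=V$ and $V^0=F(V)=\ker f^0$. As in \eqref{counit}, $f$ is an element of $\Gamma(Z)$, where $Z=H^0(\bV^\vee\otimes\bV')$. The function $t\mapsto t\cdot f$ is an invariant element of $A\otimes Z$. Together with \eqref{counit}, it defines a $p^*A$-linear morphism
\begin{equation}
\widetilde f:p^*A\otimes\bV\longrightarrow p^*A\otimes\bV'
\end{equation}
in the ind-category of $\cS$. The specializations of $\Phi_1\widetilde f$ and $\Phi_0\widetilde f$ at the identity of $T$ are $f$ and $f^0$. Let $\widetilde\bV=\ker\widetilde f$.

The fibres at $x$ of the kernel, image and cokernel of $\widetilde f$ are $A$-modules in the ind-category of $\MTS$, so they are free. Let $P_\bullet\to\C$ be a free resolution over $A$. It follows that
\begin{equation}\label{resolution}
P_\bullet\otimes_A\Phi_\lambda\widetilde\bV\longrightarrow V^\lambda
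\end{equation}
is a resolution for $\lambda=0,1$, because exactness can be tested on the fibre at $x$.

On $\cC_\lambda$, the groups $\HH^q$ are the cohomology of an exact functor to complexes of uniformly bounded length. For $\lambda=1$ one can take cellular cochains. For $\lambda=0$ one can take the \v Cech complex of a finite affine cover, by GAGA. Applying this functor to \eqref{resolution} gives a convergent spectral sequence
\begin{equation}
\operatorname{Tor}^A_m\big(\HH^q(\Phi_\lambda\widetilde\bV),\C\big)\Longrightarrow\HH^{q-m}(V^\lambda).
\end{equation}
By \eqref{fibre} and (T4), the $A$-module $\HH^q(\Phi_\lambda\widetilde\bV)$ is $\Gamma(H^q(\widetilde\bV))$. Since $H^q(\widetilde\bV)$ is an $A$-module in the ind-category of $\MTS$, it is free. Therefore
\begin{equation}\label{common}
\HH^q(V^\lambda)\cong\Gamma(H^q(\widetilde\bV))\otimes_A\C,
\end{equation}
and the right side does not depend on $\lambda$.

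The fibre of $\widetilde\bV$ at $x$ is the family of subspaces $t\cdot V_x\subset\Gamma(\bV_x)$, for $t\in T$. So $\widetilde\bV$ depends only on the sub-object $V\subset\Phi_1\bV$. As in the proof of Proposition \ref{equivalence}, the graph of a morphism $u:V\to V'$ gives the graph of a $p^*A$-linear morphism $\widetilde\bV\to\widetilde\bV'$, which specializes to $u$ and to $F(u)$. Hence the isomorphism obtained from \eqref{common} is independent of the choices and functorial.
\end{proof}

\begin{proof}[\textup{\textbf{Proof of Theorem \ref{main}}}]
Propositions \ref{equivalence} and \ref{semistable} give the equivalence, with properties (1), (2), (3) and (5). Property (4) is Proposition \ref{cohomology}.
\end{proof}

\section{Applications and consequences}
\subsection{Logarithmic connections with nilpotent residues}
\begin{proof}[\textup{\textbf{Proof of Corollary \ref{cor1}}}]
Deligne's canonical extension \cite{De1970} is a tensor equivalence from flat bundles with unipotent local monodromy to logarithmic flat bundles with nilpotent residues. For $a\in(-1,0]$ and $\alpha\in\sqrt{-1}\,\R$, we have $\exp(2\pi\sqrt{-1}(a-2\alpha))=1$ if and only if $a=\alpha=0$. By Theorem \ref{main}(5), $V$ has unipotent local monodromy exactly when $F(V)$ has integral weights and nilpotent residues. A filtered bundle $E$ with integral weights is determined by $\cP_0E$. Its Chern character and its semi-stability are those of $\cP_0E$.
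\end{proof}

\subsection{The pro-algebraic fundamental group}
\begin{proof}[\textup{\textbf{Proof of Corollary \ref{cor2}}}]
The Tannaka group of $\Flat(X)$ at $x$ is $\pi_1^{\rm alg}(X,x)$. The equivalence $F$ respects tensor products and the fibre functors at $x$, which gives the first assertion. For $t\in\R^*$, the functor $(E,\theta)\mapsto(E,t\theta)$ preserves semi-stability, the conditions \eqref{chern}, and pure imaginary residues. It commutes with tensor products, pull-backs and the fibre functor. These functors define the action, and Theorem \ref{main}(2) gives its compatibility with morphisms.
\end{proof}

It follows that for any linear algebraic group $G$, reductive or not, homomorphisms $\pi_1(X,x)\to G(\C)$ correspond bijectively to isomorphism classes of Higgs $G$-torsors framed at $x$. Here a Higgs $G$-torsor means an exact $\C$-linear tensor functor from the representations of $G$ to $\Higgs(\ol X,D)$.

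\subsection{Deformations}
Let $B$ be an Artin local $\C$-algebra with maximal ideal $\mathfrak m$. A deformation of $E\in\Higgs(\ol X,D)$ over $B$ is a filtered Higgs bundle $\widehat E$ with an action of $B$, which locally has an adapted frame over $\cO_{\ol X}(*D)\otimes B$, together with an isomorphism $\widehat E/\mathfrak m\widehat E\cong E$. Thus the weights are fixed, while the residues are free to vary.

\begin{proof}[\textup{\textbf{Proof of Corollary \ref{cor3}}}]
Put $E=F(V)$. A deformation $\widehat E$ is a successive extension of copies of $E$, so it belongs to $\Higgs(\ol X,D)$. Its fibre $\widehat E_x$ is free over $B$. Conversely, let $\widehat E$ be an object of $\Higgs(\ol X,D)$ with an action of $B$, such that $\widehat E_x$ is free and $\widehat E/\mathfrak m\widehat E\cong E$. The maps
\begin{equation}
(\mathfrak m^j/\mathfrak m^{j+1})\otimes E\longrightarrow\mathfrak m^j\widehat E/\mathfrak m^{j+1}\widehat E
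\end{equation}
are isomorphisms at $x$, hence isomorphisms by Lemma \ref{abelian}. So an adapted frame of $E$ lifts to an adapted frame of $\widehat E$ over $\cO_{\ol X}(*D)\otimes B$.

Deformations of $E$ are therefore the $B$-modules in $\Higgs(\ol X,D)$ with free fibre at $x$ and with a given identification of their reduction with $E$. Deformations of $V$ have the same description in $\Flat(X)$. The functor $F$ is $\C$-linear and exact and preserves the fibre at $x$. It identifies the two groupoids, compatibly with framings and with change of $B$. Framed deformations of $V$ over $B$ are the lifts of $\rho$ to $GL_r(B)$, which gives the last assertion.
\end{proof}

\subsection{Lefschetz and vanishing theorems}
Theorem \ref{main} also transfers topological statements to semi-stable Higgs bundles.

\begin{corollary}
Let $g:(\ol Y,D_Y)\to(\ol X,D)$ be a morphism of pairs.
\begin{enumerate}
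\item If $\pi_1(Y)\to\pi_1(X)$ is surjective, then $g^*:\Higgs(\ol X,D)\to\Higgs(\ol Y,D_Y)$ is fully faithful. If it is bijective, then $g^*$ is an equivalence.
\item If $X$ is affine, then $\HH^q(E)=0$ for all $E\in\Higgs(\ol X,D)$ and all $q>n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Both statements hold for flat bundles. For (2), this is because an affine manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$. Apply Theorem \ref{main}(2) and (4).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba2026}B. Bakker, Non-abelian Hodge theory for non-proper varieties and the linear Shafarevich conjecture. arXiv:2603.23467, 2026.
\bibitem{BBT2024}B. Bakker, Y. Brunebarbe and J. Tsimerman, The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms. arXiv:2408.16441, 2024.
\bibitem{Bi1997}O. Biquard, Fibr\'es de Higgs et connexions int\'egrables: le cas logarithmique (diviseur lisse). Ann Sci \'Ecole Norm Sup (4), 1997, \textbf{30}: 41--96.
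\bibitem{CJY2019}T. C. Collins, A. Jacob and S. T. Yau, Poisson metrics on flat vector bundles over non-compact curves. Comm Anal Geom, 2019, \textbf{27}: 529--597.
\bibitem{Co1988}K. Corlette, Flat $G$-bundles with canonical metrics. J Differential Geom, 1988, \textbf{28}: 361--382.
\bibitem{DE2022}M. D'Addezio and H. Esnault, On the universal extensions in Tannakian categories. Int Math Res Not, 2022.
\bibitem{De1970}P. Deligne, \'Equations diff\'erentielles \`a points singuliers r\'eguliers. Lecture Notes in Math 163, Springer, 1970.
\bibitem{De1971}P. Deligne, Th\'eorie de Hodge II. Publ Math IH\'ES, 1971, \textbf{40}: 5--57.
\bibitem{DM1982}P. Deligne and J. S. Milne, Tannakian categories. In: Lecture Notes in Math 900, Springer, 1982, 101--228.
\bibitem{Do1987}S. K. Donaldson, Twisted harmonic maps and the self-duality equations. Proc London Math Soc (3), 1987, \textbf{55}: 127--131.
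\bibitem{GM1988}M. Goresky and R. MacPherson, Stratified Morse theory. Springer, 1988.
\bibitem{Ha1998}R. Hain, The Hodge de Rham theory of relative Malcev completion. Ann Sci \'Ecole Norm Sup (4), 1998, \textbf{31}: 47--92.
\bibitem{HZ1987}R. Hain and S. Zucker, Unipotent variations of mixed Hodge structure. Invent Math, 1987, \textbf{88}: 83--124.
\bibitem{Hi1987}N. J. Hitchin, The self-duality equations on a Riemann surface. Proc London Math Soc (3), 1987, \textbf{55}: 59--126.
\bibitem{IS2008}J. N. Iyer and C. T. Simpson, The Chern character of a parabolic bundle, and a parabolic corollary of Reznikov's theorem. In: Geometry and dynamics of groups and spaces, Progr Math 265, Birkh\"auser, 2008.
\bibitem{JL2026}T. Jiang and J. Li, Parabolic Bogomolov--Gieseker inequality and pluriharmonic metrics on regular parabolic Higgs sheaves over compact K\"ahler manifolds. arXiv:2608.23787, 2026.
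\bibitem{JZ1997}J. Jost and K. Zuo, Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties. J Differential Geom, 1997, \textbf{47}: 469--503.
\bibitem{La2022}A. Langer, Nearby cycles and semipositivity in positive characteristic. J Eur Math Soc, 2022, \textbf{24}.
\bibitem{Mo2006}T. Mochizuki, Kobayashi--Hitchin correspondence for tame harmonic bundles and an application. Ast\'erisque 309, 2006.
\bibitem{Mo2007}T. Mochizuki, Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II. Mem Amer Math Soc, 2007, \textbf{185}, nos.\ 869 and 870.
\bibitem{Mo2015}T. Mochizuki, Mixed twistor $\mathcal D$-modules. Lecture Notes in Math 2125, Springer, 2015.
\bibitem{Mo2020}T. Mochizuki, Kobayashi--Hitchin correspondence for analytically stable bundles. Trans Amer Math Soc, 2020, \textbf{373}: 551--596.
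\bibitem{Mor1978}J. W. Morgan, The algebraic topology of smooth algebraic varieties. Publ Math IH\'ES, 1978, \textbf{48}: 137--204.
\bibitem{Pr2016}J. P. Pridham, Real non-abelian mixed Hodge structures for quasi-projective varieties: formality and splitting. Mem Amer Math Soc, 2016, \textbf{243}.
\bibitem{Sa2005}C. Sabbah, Polarizable twistor $\mathcal D$-modules. Ast\'erisque 300, 2005.
\bibitem{Si1988}C. T. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization. J Amer Math Soc, 1988, \textbf{1}: 867--918.
\bibitem{Si1990}C. T. Simpson, Harmonic bundles on noncompact curves. J Amer Math Soc, 1990, \textbf{3}: 713--770.
\bibitem{Si1992}C. T. Simpson, Higgs bundles and local systems. Publ Math IH\'ES, 1992, \textbf{75}: 5--95.
\bibitem{Si1994}C. T. Simpson, Moduli of representations of the fundamental group of a smooth projective variety II. Publ Math IH\'ES, 1994, \textbf{80}: 5--79.
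\bibitem{Si1997}C. T. Simpson, Mixed twistor structures. arXiv:alg-geom/9705006, 1997.
\bibitem{Ta}C. H. Taher, Calculating the parabolic Chern character of a locally abelian parabolic bundle. Preprint, 2009.
\bibitem{Tr2026}Q.-A. Tran, The non-abelian Hodge correspondence for extensions on quasi-projective curves. arXiv:2609.26896, 2026.
\bibitem{WZ2021}D. Wu and X. Zhang, Poisson metrics and Higgs bundles over noncompact K\"ahler manifolds. arXiv:2109.01776, 2021.
\end{thebibliography}
\end{document}
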